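\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thmm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\1}{\mathbf 1}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\m}{\mathfrak m}
\newcommand{\Vn}{V^{\natural}}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ad}{ad}

\begin{document}
\begin{center}
{\Large\bf Griess Algebras and Real Forms of Holomorphic\\[2mm]
Vertex Operator Algebras of Central Charge 24}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $V$ be a strongly rational, holomorphic vertex operator algebra of
central charge $24$ with $V_1=0$. Without assuming unitarity, we show that
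$V$ is determined by the commutative algebra $V_2$. We also show that the
signatures of the homogeneous pieces of any real form of $V$ are the
coefficients of one of four modular functions: the McKay--Thompson series of
the Monster classes $1A$, $2A$, $2B$, or $\sqrt{j(2\tau)-1728}$. It follows
that $V$ is unitary as soon as the algebra $V_2$ has a positive-definite
real form.
\end{abstract}

\section{Introduction}

The Leech lattice is the only even, unimodular, positive-definite lattice of
rank $24$ with no roots. Frenkel, Lepowsky and Meurman [FLM] conjectured
that the Moonshine module $\Vn$ has a similar characterization among vertex
operator algebras. The two statements differ in an important respect.
Positivity is a hypothesis in the theorem on lattices, whereas a vertex
operator algebra is a complex object. It is not known in advance to have a
real form, and the real forms that it does have may be indefinite.

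Dong and Mason [DM1] began the study of strongly rational, holomorphic
vertex operator algebras of central charge at most $24$ with no assumption
of unitarity, following Schellekens [S]. For $c=24$ and $V_1\ne0$ the
classification is now complete (see [EMS], [MS], [BLS] and the references
there), and all $70$ algebras have turned out to be unitary ([La], [CGGH]).
There remains case (a) of Theorem 3 of [DM1], in which $V_1=0$. We say that
such a $V$ is of {\em moonshine type}. Dong and Mason proved that its Griess
algebra $B=V_2$, with product $ab=a_1b$, is simple. It is known that
$V\cong\Vn$ if $B$ is isomorphic to $\Vn_2$ [DGL], or if $V$ contains two
orthogonal Ising vectors [ALY]. A conditional uniqueness theorem for unitary
$V$ is given in [CC].

The purpose of this paper is to study an arbitrary $V$ of moonshine type,
with no positivity and no given automorphisms or Virasoro vectors. We do not
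prove the conjecture of [FLM]. We show that the isomorphism type, the
symmetries and the unitarity of $V$ are all decided by the
finite-dimensional algebra $B$, and that a real form of $V$ can fail to be
positive in at most three ways.

\begin{thmm}\label{t1}
Let $V$ and $V'$ be of moonshine type. Then $V$ is generated by $V_2$, and
every isomorphism of algebras $V_2\to V_2'$ extends uniquely to an
isomorphism of vertex operator algebras $V\to V'$. In particular
$\Aut V=\Aut B$.
\end{thmm}

A {\em real form} $V_\R$ of $V$ is the space of fixed points of an
antilinear automorphism of order two. The invariant bilinear form of $V$,
normalized by $(\1,\1)=1$, is real on $V_\R$. Let $s_n$ be its signature on
$(V_\R)_{n+1}$, that is, the number of positive squares minus the number of
negative squares. The {\em signature character} of $V_\R$ is
$$f(\tau)=\sum_{n\ge-1}s_nq^n,\qquad q=e^{2\pi i\tau}.$$
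We write $J=j-744$ and $t=(\eta(\tau)/\eta(2\tau))^{24}$.

\begin{thmm}\label{t2}
Let $V$ be of moonshine type. The signature character of any real form of
$V$ is one of the following:

(a) $J=q^{-1}+196884q+\cdots$,

(b) $t+24+4096/t=q^{-1}+4372q+\cdots$,

(c) $t+24=q^{-1}+276q+\cdots$,

(d) $\sqrt{j(2\tau)-1728}=q^{-1}-492q+\cdots$.
\end{thmm}

The first three functions are the McKay--Thompson series of the classes
$1A$, $2A$, $2B$ of the Monster [CN], and they are the signature characters
of the three real forms of $\Vn$. So the two involution classes of the
Monster can be seen in the real forms of $V$, although $V$ is not known to
have any nontrivial automorphism. We have not been able to exclude (d). An
example of it would be a counterexample to the conjecture of [FLM].

Recall that $V$ is {\em unitary} if it has a positive-definite real form
[DL].

\begin{thmm}\label{t3}
Let $V$ be of moonshine type. The following are equivalent:

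(a) $V$ is unitary.

(b) The algebra $B$ has a real form on which the quadratic form
$a\mapsto\tr_B o(a^2)$ is positive-definite.

(c) The algebra $B$ has a real form on which this quadratic form is positive
on some subspace of dimension greater than $100628$.
\end{thmm}

The case $V'=\Vn$ of Theorem \ref{t1} is the result of [DGL] quoted above,
which was proved using Ising vectors in $\Vn_2$. Our proof compares
correlation functions instead. It uses trace formulas of the kind found by
Norton and Matsuo [Ma] and derived from modular invariance by H\"ohn [H]. In
particular, Matsuo's formula for a trace of five operators is the source of
the idea that traces on $B$ determine the five-point function. The proof of
Theorem \ref{t2} rests on Borcherds' Lie algebra and twisted denominator
identity [B]. The new point is that a real form of $V$ gives an involution
of this Lie algebra, not known to come from $V$, whose traces are the
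signatures. The resulting functional equations are of the type studied by
Mahler [Mah] and in the theory of completely replicable functions [ACMS]. We
solve them directly.

Section 2 contains the trace formulas and the facts about the Lie algebra
that we need. Theorem \ref{t1} is proved in Section 3, and Theorems \ref{t2}
and \ref{t3} in Section 4.

\section{Preliminary results}

We use the notation of [FLM] and [FHL]. Throughout, $V$ is of moonshine
type: it is rational, $C_2$-cofinite, holomorphic and of CFT type, with
$c=24$ and $V_1=0$. Its graded character is $J=\sum c_nq^n$ [DM1, Lemma
2.1], so $\dim V_{n+1}=c_n$. It carries a unique invariant bilinear form
with $(\1,\1)=1$, which is symmetric and non-degenerate [Li]. (The opposite
sign is used in [DM1].) We write $o(v)=v_{k-1}$ for $v\in V_k$. The algebra
$B$ is commutative with identity $\omega/2$. For $a,b\in B$ and $v,w\in V$
we have
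\begin{equation}\label{2.1}
a_3b=(a,b)\1,\qquad a_2b=0,\qquad (a_nv,w)=(v,a_{2-n}w).
\end{equation}

Let $P_h$ be the space of primary vectors of weight $h$, and let
$V_\omega\cong L(24,0)$ be the Virasoro module generated by $\1$. The Verma
module of central charge $24$ and weight $h>0$ is irreducible [KR], and we
denote it by $L(24,h)$. For $h>0$, the space $P_h$ is the orthogonal
complement in $V_h$ of the descendants of vectors of lower weight. Induction
on $h$ therefore gives an orthogonal decomposition
\begin{equation}\label{2.2}
V=V_\omega\oplus V^\perp,\qquad
V^\perp=\bigoplus_{h\ge2}L(24,h)\otimes P_h ,
\end{equation}
and the form is non-degenerate on each $P_h$.

We recall some results of Zhu [Z, Sections 4 and 5]. There is an isomorphism
$\Phi$ from $V$ to the genus one vertex operator algebra $(V,Y[\ ])$. It is
the exponential of a combination of the $L(n)$ with $n\geq1$, so it fixes
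primary vectors. Put
$$Z(v,\tau)=\tr_V o(\Phi v)q^{L(0)-1}.$$
For $v\in V_k$ this is a modular form of weight $k$ on $SL(2,\Z)$,
holomorphic in the upper half-plane. The multiplier is trivial because
$Z(\1,\tau)=J$. For $n\ge1$, Zhu's recursion expresses $Z(L(-n)v,\tau)$ in
terms of $Z$ on vectors of lower weight in the Virasoro module generated by
$v$, by formulas that do not depend on $V$. In particular the restriction of
$Z$ to $V_\omega$ is the same for all $V$.

\begin{lem}\label{l2.1}
If $v\in V^\perp$ has weight at most $11$, then $Z(v,\tau)=0$. Moreover
\begin{equation}\label{2.3}
\tr_B o(ab)=65628\,(a,b)\qquad(a,b\in B).
\end{equation}
\end{lem}

\begin{proof}
By Zhu's recursion we may assume that $v$ is primary (cf.\ [DM2]). As
$o(v)\1=0$ and $V_1=0$, the function $Z(v,\tau)$ is a cusp form of weight
less than $12$, hence zero. So $\tr_Bo(a)=0$ for $a\in P_2$. Since
$\tr_Bo(\omega)=2\cdot196884$ and $(\omega,\omega)=12$, we get
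$\tr_Bo(a)=32814(a,\omega)$ for all $a\in B$. Now use
$(ab,\omega)=2(a,b)$.
\end{proof}

Let $u=(u_1,\dots,u_r)$ be a tuple of primary vectors of weights
$h_1,\dots,h_r\geq 2$, where either $r=2$ and $h_1=h_2$, or $r=3$. The
function $(\1,Y(u_1,z_1)\cdots Y(u_r,z_r)\1)$ is a constant $\gamma(u)$
times a fixed product of powers of the $z_i-z_k$. For $r=2$ we have
$\gamma(u)=\pm(u_1,u_2)$.

\begin{lem}\label{l2.2}
Suppose that $N=h_1+\dots+h_r\le11$. There is a constant
$\beta(h_1,\dots,h_r)$, independent of $V$ and $u$, such that
$$\tr_B o(u_1)\cdots o(u_r)=\beta(h_1,\dots,h_r)\gamma(u).$$
\end{lem}

\begin{proof}
We treat $r=3$. The case $r=2$ is the same with one variable fewer. Let
$$F_u=\tr_V\,Y(e^{h_1z_1}u_1,e^{z_1})Y(e^{h_2z_2}u_2,e^{z_2})
Y(e^{h_3z_3}u_3,e^{z_3})\,q^{L(0)-1}.$$
By [Z], $F_u$ extends to an elliptic function of each $z_i$, which is
symmetric under permutations of the pairs $(u_i,z_i)$ and has poles only on
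the diagonals. For $z_3=0$ and small $|z_1|>|z_2|>0$ it has the expansion
$$F_u=Z(Y(u_1,z_1)Y(u_2,z_2)u_3,\tau).$$
The component of weight $w$ of the argument of $Z$ gives the terms of total
degree $w-N$. By commuting Virasoro operators through the primary fields,
one sees that the projection of this argument on $V_\omega$ is $\gamma(u)$
times a series that depends only on the $h_i$. By Lemma \ref{l2.1}, the
terms of $F_u$ of total degree at most $0$ are therefore $\gamma(u)$ times
a series independent of $V$ and $u$.

Consider a linear combination $F=\sum\lambda_uF_u$, possibly involving
several $V$, such that $\sum\lambda_u\gamma(u)=0$. All its terms have
positive total degree. Suppose that $F$ has a pole of order $k\ge1$ along
$z_2=z_3=0$. The coefficient of $z_2^{-k}$ is an elliptic function of $z_1$
which can have a pole only at $0$, and which vanishes there. So it is zero,
a contradiction. By symmetry $F$ has no poles. Hence it is constant, and the
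constant is $0$.

Thus $F_u$ depends linearly on $\gamma(u)$ alone. The required trace is the
coefficient of $q$ in the constant Fourier coefficient of $F_u$.
\end{proof}

For $a,b\in B$ set $a\times b=a_0b-\frac12L(-1)(ab)$. This vector is killed
by $L(1)$, and by $L(2)$ since $V_1=0$. So it lies in $P_3$. The commutator
formula gives
\begin{equation}\label{2.4}
o(a\times b)=[o(a),o(b)].
\end{equation}
If $w\in P_h$ and $a,b\in B$, then $(w,a_{3-h}b)$ and $(a,o(w)b)$ both
equal, up to sign, the constant in the three-point function of $w,a,b$. So
\begin{equation}\label{2.5}
(w,a_{3-h}b)=\pm(a,o(w)b).
\end{equation}

\begin{lem}\label{l2.3}
The constants $\beta(3,3)$, $\beta(3,3,2)$ and $\beta(4,4)$ are non-zero.
\end{lem}

\begin{proof}
It is enough to find non-zero traces in one example. We use the
positive-definite real form of $\Vn$. Let $e$ be an Ising vector in it, and
let $B(\lambda)$ be the $\lambda$-eigenspace of $o(e)$ on $B$. The
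eigenvalues are $0,\frac12,\frac1{16},2$, and $B(2)$ is spanned by $e$. Put
$B^+=B(0)\oplus B(2)$. Multiplication by an element of $B(\frac12)$
exchanges $B^+$ with $B(\frac12)$ and preserves $B(\frac1{16})$ [Mi].

Take a real $x\ne0$ in $B(\frac12)$ and let $K$ be the restriction of
$o(e\times x)=[o(e),o(x)]$ to $B$. It is real and antisymmetric, and
$Ke=-\frac34x$. So $-\tr K^2>0$ and $\beta(3,3)\ne0$. Furthermore $K$ kills
$B(\frac1{16})$ and exchanges $B^+$ with $B(\frac12)$. So $B(\frac12)$
accounts for half the trace of the positive operator $-K^2$, and
$$-\tr K^2o(e)\ge-\tfrac14\tr K^2.$$
The vector $a=e-\omega/48$ is primary, and $o(a)=o(e)-\frac1{24}$ on $B$.
Hence $\tr K^2o(a)\neq0$ and $\beta(3,3,2)\ne0$.

The subalgebra $L(\frac12,0)\otimes L(\frac{47}2,0)$ generated by $e$ and
$\omega-e$ has dimensions $2,2,5$ in weights $2,3,4$. The descendants of
$\1$ and $a$ span a subspace of dimension $4$ in weight $4$, so the
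subalgebra contains a real $w\ne0$ in $P_4$. Modulo $L(-1)V$, the vector $w$
is a sum of products $b_{-1}b'$ with $b,b'\in B$. As $(w,w)>0$, equation
(\ref{2.5}) shows that $o(w)$ is non-zero on $B$. It is real and symmetric,
so $\beta(4,4)\ne0$.
\end{proof}

We call a vector $a_mb_n\1$, with $a,b\in B$ and $m,n\in\Z$, a {\em
quadratic monomial}.

\begin{lem}\label{l2.4}
For $h\le4$, the space $V_h$ is spanned by quadratic monomials.
\end{lem}

\begin{proof}
Let $Q$ be their span. It contains $\1$, $B$ and $L(-2)B$, and it is stable
under $L(-1)$. Take $h=3$ and then $h=4$. In each case $Q$ contains all
descendants of weight $h$, so a vector $w\in V_h$ orthogonal to $Q$ is
primary. By (\ref{2.5}), $o(w)$ vanishes on $B$. Then
$\beta(h,h)(w,w')=0$ for all $w'\in P_h$, whence $w=0$.
\end{proof}

We turn to the Lie algebra. Let $\g$ be the space of primary vectors of
weight one in $V\otimes V_{II_{1,1}}$, modulo the radical of its bilinear
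form. If a real form $V_\R$ is given, we make the construction over $\R$.
The following facts are proved in [B, Sections 5 and 6]. They use the
no-ghost theorem [B, Theorem 5.1], which requires the form on $V$ to be
non-degenerate but not to be positive.

\medskip
(I) $\g=\bigoplus_{(m,n)\in\Z^2}\g_{(m,n)}$ is a graded Lie algebra with a
non-degenerate invariant form. The subalgebra $\h=\g_{(0,0)}$ is
two-dimensional and abelian, does not depend on $V$, and acts by the
grading. For $x\in\g_\alpha$ and $y\in\g_{-\alpha}$ we have
$[x,y]=(x,y)\alpha$, where $\alpha$ is regarded as an element of $\h$.

(II) $\g$ has an involution $\kappa$ which preserves the form and is $-1$ on
$\h$. For $(m,n)\ne(0,0)$, the space $\g_{(m,n)}$ with the symmetric form
$(x,y)_0=-(x,\kappa y)$ is isometric to $V_{mn+1}$.

\medskip
The space $\g_{(m,n)}$ depends only on the Virasoro module $V$, and it
decomposes according to (\ref{2.2}). This gives:

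\medskip
(III) A subalgebra $U\subset V$ containing $\omega$ defines a graded
subalgebra $\g(U)\subset\g$, and $\dim\g(U)_{(m,n)}=\dim U_{mn+1}$ for
$(m,n)\neq(0,0)$.

\medskip
The positive-definite real form of $\Vn$ yields the monster Lie algebra
$\m$, with involution $\kappa^\natural$. By [B, Theorem 7.2], $\m$ is
generated by $\h$ and the spaces $\m_{(\pm1,n)}$. Choose an orthonormal
basis of each $\m_{(1,n)}$, let $\{e_i^\natural\}$ be the union of these
bases, and put $f_i^\natural=-\kappa^\natural e_i^\natural$. Similarly
choose orthogonal bases $\{e_i\}$ of the $\g_{(1,n)}$, with the same index
sets, such that $(e_i,e_i)_0=\epsilon_i=\pm1$. Put
$f_i=-\epsilon_i\kappa e_i$. The following is essentially Borcherds'
theorem. We include a proof because the form may be indefinite.

\begin{prop}\label{p2.5}
There is a graded isomorphism $\varphi$ from $\g$ to $\m$ (or to
$\m\otimes\C$ in the complex case) which is the identity on $\h$, preserves
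the invariant forms, and sends $e_i$ to $e_i^\natural$ and $f_i$ to
$f_i^\natural$.
\end{prop}

\begin{proof}
Since $V_1=0$, we have $\g_{(0,n)}=0$ for $n\ne0$. Together with (I) this
gives $[e_i,f_k]=\delta_{ik}\alpha_i$, where $\alpha_i$ is the degree of
$e_i$. The same relations hold in $\m$. Let
$\mathfrak d\subset\g\oplus\m$ be generated by the diagonal copy of $\h$ and
the pairs $(e_i,e_i^\natural)$, $(f_i,f_i^\natural)$. By these relations,
the part of $\mathfrak d$ of degree $(0,0)$ is the diagonal copy of $\h$.

The projection $\mathfrak d\to\m$ is onto. So the kernel of
$\mathfrak d\to\g$ is a graded ideal of $\m$ that meets $\h$ trivially, and
such an ideal is zero by (I). Hence a graded subalgebra of $\g$ maps onto
$\m$. The homogeneous pieces of $\g$ and $\m$ have the same finite
dimensions, so this subalgebra is $\g$ and the map is bijective. It
preserves the forms by (I).
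\end{proof}

\section{Proof of Theorem \ref{t1}}

\begin{prop}\label{p3.1}
$V$ is generated by $B$.
\end{prop}

\begin{proof}
Let $U$ be the subalgebra generated by $B$. Suppose that $U\ne V$, and let
$h\ge3$ be least with $U_h\ne V_h$. By Proposition \ref{p2.5},
$$\g_{(2,h-1)}=[\g_{(1,-1)},\g_{(1,h)}]+
\sum_{\substack{a+b=h-1\\a,b\ge1}}[\g_{(1,a)},\g_{(1,b)}].$$
By (III), the last sum lies in $\g(U)$, and so does the one-dimensional
space $\g_{(1,-1)}$. Therefore
$$\dim(V/U)_{2h-1}\le\dim(V/U)_{h+1}.$$
But $V/U$ is a direct sum of Verma modules, at least one of which has lowest
weight $h$. The dimensions of the levels of a Verma module are
non-decreasing, and level $h-1\ge2$ is strictly larger than level $1$. This
contradicts the inequality.
\end{proof}

Now let $\phi:B\to B'=V_2'$ be an isomorphism of algebras. It sends $\omega$
to $\omega'$, and it is an isometry by (\ref{2.3}). We use it to identify
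$B$ with $B'$. For $a^1,\dots,a^m\in B$ the correlation function
$$G=(\1,Y(a^1,z_1)\cdots Y(a^m,z_m)\1)$$
is a translation-invariant rational function with poles only on the
diagonals. It is symmetric under permutations of the pairs $(a^i,z_i)$. By
(\ref{2.1}) it is $O(z_i^{-4})$ as $z_i\to\infty$. Let $G'$ be the
corresponding function for $V'$.

\begin{prop}\label{p3.2}
$G=G'$ for all $m$ and all $a^1,\dots,a^m\in B$.
\end{prop}

\begin{proof}
We use induction on $m$, the cases $m\le1$ being trivial. By (\ref{2.1}),
the coefficients of $(z_i-z_k)^{-4}$, $(z_i-z_k)^{-3}$ and $(z_i-z_k)^{-2}$
in $G$ are given by the form and product of $B$ and by correlation functions
with fewer points. So $G-G'$ has at most simple poles, and
\begin{equation}\label{3.1}
G-G'=\frac{P(z_1,\dots,z_m)}{\prod_{i<k}(z_i-z_k)},
\end{equation}
where $P$ is a translation-invariant polynomial of degree at most $m-5$ in
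each variable. There are three cases.

\medskip
Case 1: $m\le4$. Then $P=0$.

\medskip
Case 2: $m=5$. Then $P$ is constant, and it suffices to show that $G$ and
$G'$ have the same double residue along $z_1=z_2$ and $z_3=z_4$. For $G$
this residue is the three-point function of $a^1_0a^2$, $a^3_0a^4$ and
$a^5$. Write
$$a^1_0a^2=w+\tfrac12L(-1)(a^1a^2),\quad
a^3_0a^4=\tilde w+\tfrac12L(-1)(a^3a^4),\quad a^5=a+\lambda\omega,$$
where $w=a^1\times a^2$, $\tilde w=a^3\times a^4$ and $a\in P_2$. The terms
that involve $L(-1)$ are obtained from functions with at most four points by
taking residues and derivatives. The three-point function of
$w,\tilde w,\omega$ is determined by $(w,\tilde w)$, which also comes from
such functions. The only remaining term is given by $\gamma(w,\tilde w,a)$.
By Lemma \ref{l2.2} and (\ref{2.4}),
$$\beta(3,3,2)\,\gamma(w,\tilde w,a)=
\tr_B\,[o(a^1),o(a^2)]\,[o(a^3),o(a^4)]\,o(a).$$
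The right side depends only on the algebra $B$, and $\beta(3,3,2)\ne0$. So
the two residues agree.

\medskip
Case 3: $m\ge6$. We first show that $P$ vanishes to order at least $2$ along
$z_1=z_2=z_3$. Expand $G$ in the region $|z_m|>\dots>|z_1|$. The coefficient
of a monomial in $z_1,z_2,z_3$ of total degree $d$ has the form
$$(\1,Y(a^m,z_m)\cdots Y(a^4,z_4)v),\qquad
v=a^3_{n_3}a^2_{n_2}a^1_{n_1}\1\in V_{d+6}.$$
Suppose that $d\le-2$. By Lemma \ref{l2.4}, $v$ is a linear combination of
quadratic monomials. The same linear relation holds in $V'$. Indeed, the
inner product of the difference of its two sides with any quadratic monomial
is computed from functions with at most five points. So it is zero in $V'$
as it is in $V$, and quadratic monomials span $V'_{d+6}$.

After substituting this relation, the coefficient is expressed in terms of
functions with $m-1$ points. It is therefore the same for $V$ and $V'$. So
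every monomial in the expansion of $G-G'$ has degree at least $-1$ in
$z_1,z_2,z_3$. Every monomial of the denominator in (\ref{3.1}) has degree
at least $3$ in these variables. Hence $P$ vanishes to order at least $2$
along $z_1=z_2=z_3=0$, and the claim follows by translation invariance. By
symmetry it holds along every triple diagonal.

Suppose that $P\ne0$. Its degree in $z_1$ is less than $m-1$, so it is not
divisible by all the $z_1-z_k$. We may assume that $P(z,z,z_3,\dots,z_m)$ is
non-zero. As a polynomial in $z$ this has degree at most $2(m-5)$, and it
has a double zero at each of the $m-2$ points $z_3,\dots,z_m$. This is
impossible.
\end{proof}

By Proposition \ref{p3.1}, $V$ and $V'$ are spanned by the monomials
$a^1_{n_1}\cdots a^m_{n_m}\1$. By (\ref{2.1}) and Proposition \ref{p3.2},
corresponding monomials have the same inner products. The forms are
non-degenerate, so there is a linear isomorphism $V\to V'$ sending each
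monomial to the corresponding one. It intertwines the vertex operators of
the generators, and is therefore an isomorphism of vertex operator algebras.
It is the only one that extends $\phi$, since $B$ generates $V$. This proves
Theorem \ref{t1}. \qed

\section{Real forms and their signatures}

In this section $V_\R$ is a real form of $V$ with signature character $f$.
We have $s_{-1}=1$, $s_0=0$ and $|s_n|\le c_n$. So $f$ is holomorphic in the
upper half-plane, and
\begin{equation}\label{4.1}
|f(iy)|\le J(iy)\qquad(y>0).
\end{equation}

We need some classical facts about $\Gamma_0(2)$. Its field of modular
functions is $\C(t)$, and the functions in it that are holomorphic in the
upper half-plane are the Laurent polynomials in $t$. Put
$$u=1/t=q\prod_{n\ge1}(1+q^n)^{24}=q+24q^2+\cdots.$$
Then $t=q^{-1}-24+276q-\cdots$, and $u(iy)\to+\infty$ as $y\to0$. Moreover
\begin{gather}
J(\tau)=t+24+196608u+2^{24}u^2,\qquad
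J(2\tau)=t^2+48t+24+4096u,\label{4.2}\\
u(\tfrac\tau2)+u(\tfrac{\tau+1}2)=48u+4096u^2,\qquad
u(\tfrac\tau2)\,u(\tfrac{\tau+1}2)=-u.\label{4.3}
\end{gather}

\medskip\noindent{\bf Proof of Theorem \ref{t2}.} The proof has five steps.

\medskip
Step 1: There is a graded automorphism $g$ of $\m$ with $g^2=1$, fixing
$\m_{(1,-1)}$, such that $\tr(g|\m_{(m,n)})=s_{mn}$ for $(m,n)\neq(0,0)$.

Let $\g$ be the real Lie algebra of $V_\R$, and let $\varphi$ be as in
Proposition \ref{p2.5}. Put $g=\kappa^\natural\varphi\kappa\varphi^{-1}$.
This automorphism fixes $\h$, and it multiplies $e_i^\natural$ and
$f_i^\natural$ by $\epsilon_i$. So $g^2=1$. It fixes $\m_{(1,-1)}$ because
$(\1,\1)=1$. For $x,y\in\g_{(m,n)}$,
$$(x,y)_0=-(\varphi x,\kappa^\natural g\varphi y)=(\varphi x,g\varphi y)_0.$$
The form $(\ ,\ )_0$ is positive-definite on $\m_{(m,n)}$, and this equation
shows that $g$ is self-adjoint. So the signature of $\g_{(m,n)}$ is the
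trace of $g$. By (II) this signature is $s_{mn}$.

\medskip
Step 2: Define polynomials $F_m$ by
$-\log\big(p(f(p)-X)\big)=\sum_{m\geq 1}F_m(X)p^m/m$, where
$f(p)=\sum s_np^n$. Put $f_a=f$ for odd $a$ and $f_a=J$ for even $a$. Then
\begin{equation}\label{4.4}
F_m(f(\tau))=\sum_{ad=m}\ \sum_{0\le b<d}f_a\Big(\frac{a\tau+b}d\Big).
\end{equation}

Let $e$ span $\m_{(1,-1)}$. By Jurisich's theorem [J, Theorem 5.1 and
Section 6], the Lie algebra $\bigoplus_{m,n\ge1}\m_{(m,n)}$ is free on the
sum of the spaces $(\ad e)^l\m_{(1,k)}$, $0\le l<k$, each of which is a copy
of $\m_{(1,k)}$. So the trace of $g$ on the generators of degree $(m,n)$ is
$s_{m+n-1}$. We compute the trace of $g$ on the enveloping algebra, first as
a tensor algebra and then by the Poincar\'e--Birkhoff--Witt theorem. This
gives
$$1-\sum_{m,n\ge1}s_{m+n-1}p^mq^n=
\exp\Big(-\sum_{a,m,n\ge1}\tr(g^a|\m_{(m,n)})\frac{p^{am}q^{an}}a\Big).$$
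The left side is $p(f(p)-f(q))/(1-p/q)$. By Step 1, the trace on the right
is the coefficient of $q^{mn}$ in $f_a$. Taking logarithms and comparing
coefficients of $p^m$ gives (\ref{4.4}).

The case $V_\R=\Vn_\R$ gives the same identity for $J$, with polynomials
that we call $F^J_m$. From the definition,
$$F_2=X^2-2s_1,\qquad F_3=X^3-3s_1X-3s_2,$$
and for $m\ge4$ we have $F_m=X^m-ms_1X^{m-2}-ms_2X^{m-3}+\cdots$. The same
formulas hold for $F_m^J$ with $c_n$ in place of $s_n$.

\medskip
Step 3: There are $\alpha_1,\alpha_2\in\C$ and $R\in\C(t)$ such that
\begin{equation}\label{4.5}
\big(J(\tau)-J(2\tau)^2-\alpha_2\big)f^2+\big(2s_2J(2\tau)-\alpha_1\big)f+R=0.
\end{equation}

Put $x_1=f(\tau/2)$, $x_2=f((\tau+1)/2)$ and $x_3=J(2\tau)$. Let
$\sigma_1,\sigma_2,\sigma_3$ be their elementary symmetric functions. Below,
$f$ and $J$ without an argument mean $f(\tau)$ and $J(\tau)$. The case $m=2$
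of (\ref{4.4}) is
\begin{equation}\label{4.6}
\sigma_1=x_1+x_2+x_3=f^2-2s_1.
\end{equation}
Apply (\ref{4.4}) at $\tau/2$ and $(\tau+1)/2$, and its version for $J$ at
$2\tau$. Comparing with (\ref{4.4}) for $m=4$ and $m=6$, we obtain
\begin{align*}
F_2(x_1)+F_2(x_2)+F_2^J(x_3)&=F_4(f)+2J,\\
F_3(x_1)+F_3(x_2)+F_3^J(x_3)&=F_6(f).
\end{align*}
The first equation and (\ref{4.6}) give
$$\sigma_2=2s_2f-J+\text{const}.$$
The second gives
$$x_1^3+x_2^3+x_3^3=F_6(f)+3s_1\sigma_1+3(c_1-s_1)x_3+\text{const}.$$
Substitute these in Newton's formula
$3\sigma_3=x_1^3+x_2^3+x_3^3-\sigma_1^3+3\sigma_1\sigma_2$. The terms in
$f^6$, $f^4$ and $f^3$ cancel, and we are left with
$$\sigma_3=-f^2J+2s_1J+(c_1-s_1)x_3+\alpha_2f^2+\alpha_1f+\alpha_0$$
for some constants $\alpha_i$. The identity
$x_3^3-\sigma_1x_3^2+\sigma_2x_3-\sigma_3=0$ is now (\ref{4.5}).

The coefficient of $f^2$ in (\ref{4.5}) is non-zero. So $f$ has at most two
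images under $\Gamma_0(2)$, and its stabilizer has index $1$ or $2$.

\medskip
Step 4: If the index is $1$, then $f$ is one of (a), (b), (c).

By (\ref{4.5}), $f$ is meromorphic at the cusps, so it is a Laurent
polynomial in $t$. By (\ref{4.1}) and (\ref{4.2}) its degree in $u$ is at
most $2$. Hence
$$f=t+24+H,\qquad H=a_1u+a_2u^2,\qquad s_1=276+a_1.$$
Put $\rho=48u+4096u^2$. By (\ref{4.3}),
$$x_1+x_2=-4096u+a_1\rho+a_2(\rho^2+2u).$$
By (\ref{4.6}) and (\ref{4.2}),
$$x_1+x_2=-4096u+2a_2u+48H+H^2.$$
So $a_1\rho+a_2\rho^2=48H+H^2$. If $a_2=0$, the coefficient of $u^2$ gives
$a_1=4096$ or $a_1=0$. These are (b) and (c). If $a_2\ne0$, the coefficients
of $u^4$ and $u^3$ give $a_2=2^{24}$ and $a_1=196608$. This is (a).

\medskip
Step 5: If the index is $2$, then $f$ is (d).

The group $\Gamma_0(2)$ is generated by $-1$,
$T=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and
$\left(\begin{smallmatrix}1&0\\2&1\end{smallmatrix}\right)$. So its only
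subgroup of index $2$ containing $-1$ and $T$ is $\Gamma_0(4)$, and this is
the stabilizer of $f$. The operator $U_2$ lowers the level from $4$ to $2$
[AL, Lemma 7], so $x_1+x_2$ is invariant under $\Gamma_0(2)$. By
(\ref{4.6}), so is $f^2$. Hence the other image of $f$ is $-f$. Both $f$ and
$-f$ satisfy (\ref{4.5}). It follows that $f^2\in\C(t)$ and
$2s_2J(2\tau)=\alpha_1$. In particular
\begin{equation}\label{4.7}
s_2=0.
\end{equation}

Let $f_*=q^{-1}-492q-\cdots$ be the function in (d). It is holomorphic in
the upper half-plane and involves only odd powers of $q$. By (\ref{4.2}),
$f_*^2=(t-8)^2(t+64)/t$. Put
$$\psi=f_*/(1-8u)=t\sqrt{1+64u}=q^{-1}+8+\cdots.$$
Then $\psi$ is invariant under $T$, and $\psi^2=t(t+64)$ is not a square in
$\C(t)$. So $\psi$ transforms under $\Gamma_0(2)$ with the same sign as $f$,
and $f/\psi\in\C(t)$. The square of $f/\psi$ has at most a simple pole at
$t=-64$, and no other pole with $t\neq0,\infty$. So $f/\psi$ is a Laurent
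polynomial in $t$. It takes the value $1$ at $q=0$, so it is a polynomial in
$u$.

As $u(iy)\to\infty$, the function $\psi$ has the size of $u^{-1/2}$. By
(\ref{4.1}) and (\ref{4.2}), the degree of $f/\psi$ is therefore at most
$2$. Since $s_0=0$, we conclude that
$$f=\psi(1-8u+bu^2)=f_*+b(q+56q^2+\cdots)$$
for some constant $b$. By (\ref{4.7}), $b=0$. \qed

\medskip
The Monster is the full automorphism group of $\Vn$, and it preserves the
positive-definite real form [FLM]. If $\theta$ is the conjugation that
defines this real form, then the real forms of $\Vn$ are those defined by
$\theta x$, where $x$ is an element of the Monster with $x^2=1$. The
signature character of such a form is the graded trace of $x$. So (a), (b)
and (c) occur for $\Vn$, and (d) does not.

\medskip\noindent{\bf Proof of Theorem \ref{t3}.} By (\ref{2.3}), the
quadratic form in the statement is a positive multiple of $(a,a)$. So (a)
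implies (b), and clearly (b) implies (c).

Assume (c). The complex conjugate $\overline V$ of $V$ is again of moonshine
type, and the given real form of $B$ defines an isomorphism of algebras
$B\to\overline V_2$. By Theorem \ref{t1} this extends to an antilinear
automorphism of $V$. Its square is trivial on $B$, hence on $V$. So we
obtain a real form $V_\R$ that extends the given real form of $B$.

The number of positive squares on $(V_\R)_2$ is $(196884+s_1)/2$. In the
four cases of Theorem \ref{t2} this number is
$$196884,\qquad100628,\qquad98580,\qquad98196.$$
So $f=J$. Thus $s_n=\dim V_{n+1}$ for every $n$, and $V_\R$ is
positive-definite. \qed

\end{document}
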